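\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ee}{\varepsilon}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{A characterization of the Banach spaces of bounded distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space has bounded distortion if and only if each of its infinite dimensional subspaces contains either $\ell_1$ or, with uniform constants, a block stable, asymptotic $c_0$ basic sequence. It follows that every Banach space contains $\ell_1$, a block stable asymptotic $c_0$ sequence, or an arbitrarily distortable subspace. In particular, a space which has finite cotype, or which has the $\xi$-Schur property for some $\xi>0$, is either $\ell_1$ saturated or has an arbitrarily distortable subspace.
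\end{abstract}

\maketitle

\section{Introduction}

The study of distortion begins with a theorem of James \cite{James}. Here and below, Banach spaces are real and infinite dimensional, and subspaces are closed and infinite dimensional.

\begin{theorem}\label{james}
Let $|\cdot|$ be an equivalent norm on $\ell_1$ or $c_0$, and let $\ee>0$. Then there is a block subspace on which $|\cdot|$ is $(1+\ee)$-equivalent to a multiple of the usual norm.
\end{theorem}

Say that an equivalent norm $|\cdot|$ is $D$-\emph{stable} on a subspace $Z$ if $|x|\le D|y|$ for all $x,y\in S_Z$. A space is \emph{distortable} if for some $D>1$ it has an equivalent norm which is $D$-stable on no subspace. It is \emph{arbitrarily distortable} if this is true for every $D$. A space has $D$-\emph{bounded distortion} if every equivalent norm on any of its subspaces is $D$-stable on a further subspace, and it has \emph{bounded distortion} if this holds for some $D$.

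Schlumprecht \cite{Sch} constructed the first arbitrarily distortable space. Odell and Schlumprecht \cite{OS} proved that $\ell_p$, $1<p<\infty$, is arbitrarily distortable, and that a space with no distortable subspace contains $\ell_1$ or $c_0$. This leaves the problem of identifying the spaces of bounded distortion (see \cite{DLT}). Work of Milman and Tomczak-Jaegermann \cite{MT}, Maurey \cite{Maurey}, and Tomczak-Jaegermann \cite{TJ} gives the following necessary conditions.

\begin{theorem}\label{known}
A space of bounded distortion contains an unconditional basic sequence which is asymptotic $\ell_p$ for some $1\le p\le\infty$, and it contains $\ell_1^n$ uniformly.
\end{theorem}

Attention then turned to spaces which resemble $\ell_1$ without containing it, and to ordinal measures of that resemblance \cite{OTW,ADKM,Pel,BCM}. One such measure is the $\xi$-Schur property, which requires every normalized, weakly null sequence to have an $\ell_1^\xi$-spreading model subsequence. Beanland and Causey \cite{BC} characterize it by a Grothendieck compactness principle. Their examples show that reflexive spaces occur at every countable level of this hierarchy.

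Our main result is a condition which is both necessary and sufficient for bounded distortion. Roughly, a basis is \emph{block stable} if the norm of a sum of successive blocks depends, up to a constant, only on the norms and the locations of the blocks. Precise definitions are in Section 2.

\begin{theorem}\label{main}
For a Banach space $X$, the following are equivalent.
\begin{enumerate}[(i)]
\item $X$ has bounded distortion.
\item There is a constant $C$ such that every subspace of $X$ contains either a copy of $\ell_1$ or a $C$-block stable, $C$-asymptotic $c_0$ basic sequence.
\end{enumerate}
The constant in either statement can be bounded in terms of the constant in the other.
\end{theorem}

\begin{corollary}\label{tri}
A Banach space has no arbitrarily distortable subspace if and only if each of its subspaces contains $\ell_1$ or a block stable, asymptotic $c_0$ basic sequence.
\end{corollary}

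By Theorem \ref{known}, spaces of nontrivial type have arbitrarily distortable subspaces. The next corollary gives the corresponding result for cotype, and it covers every nontrivial level of the Schur hierarchy.

\begin{corollary}\label{schur}
Suppose that $X$ has finite cotype, or that $X$ is $\xi$-Schur for some $\xi>0$. Then either $X$ is $\ell_1$ saturated, in which case no subspace of $X$ is distortable, or $X$ has an arbitrarily distortable subspace.
\end{corollary}

In Section 3, we prove that bounded distortion produces a block stable sequence. In Section 4, we show that unless this sequence leads to an asymptotic $c_0$ subspace, one can also arrange a lower $q$-estimate for disjointly supported vectors. In Section 5, we give explicit norms which arbitrarily distort any space that has these two properties and does not contain $\ell_1$. Section 6 contains the implication $(ii)\Rightarrow(i)$ and completes the proofs. Section 7 gives examples.

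\begin{rem}
Several earlier ideas enter the proofs. Bounded distortion was used to keep constants under control through a transfinite induction in \cite{TJ} and \cite{Pel}. The patterns of Section 3 are relatives of the types of \cite{KM} and of the repeated averages of \cite{AMT}. The measure obtained by multiplying a vector by its norming functional is central to \cite{OS} and \cite{Maurey}. The ultrafilter limits of functionals along a well-founded tree in Section 6 follow \cite[Proposition 3.2]{BC}. Of Theorem \ref{known}, we use only the existence of an unconditional basic sequence \cite{TJ}.
\end{rem}

\section{Definitions}

Let $(e_n)$ be a basic sequence. We write $x(n)$ for the coordinates of a vector or functional $x$, and $Ex$ for the restriction of $x$ to $E\subset\nn$. Relations such as $x<y$ and $n\le x$ refer to supports. For block subspaces, $Z\le Y$ means that all but finitely many basis vectors of $Z$ lie in $Y$. By diagonalization, a countable decreasing chain of block subspaces has a lower bound. When a space with a basis has $D$-bounded distortion, we enlarge $D$ slightly so that the stabilizing subspaces can be taken to be block subspaces.

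\begin{definition}
A basic sequence is $C$-\emph{block stable} if
$$\Bigl\|\sum_{j=1}^n y_j\Bigr\|\le C\Bigl\|\sum_{j=1}^n x_j\Bigr\|$$
whenever $J_1<\ldots<J_n$ are intervals, $x_j$ and $y_j$ are supported in $J_j$, and $\|y_j\|\le\|x_j\|$. It is $K$-\emph{asymptotic} $\ell_p$ if
$$K^{-1}\Bigl(\sum_{j=1}^n\|x_j\|^p\Bigr)^{1/p}\le\Bigl\|\sum_{j=1}^n x_j\Bigr\|\le K\Bigl(\sum_{j=1}^n\|x_j\|^p\Bigr)^{1/p}$$
whenever $n\le x_1<\ldots<x_n$. For $p=\infty$ we use the maximum and say \emph{asymptotic} $c_0$.
\end{definition}

Block stability goes back to \cite{CJT}; see \cite{OSZ} for the terminology. Both properties pass to block sequences with the same constants, and a $C$-block stable sequence is $C$-unconditional. For a $1$-unconditional basis, $C$-block stability is equivalent to the inequality
\begin{equation}\label{pair}
\sum_j\|J_jg\|\,\|J_jx\|\le C\|g\|\,\|x\|\qquad(x\in X,\ g\in X^*)
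\end{equation}
for all successive intervals $J_j$. To obtain \eqref{pair}, replace $J_jx$ by a vector of the same norm which norms $J_jg$. For the converse, let $g$ norm $\sum y_j$.

Fix a free ultrafilter $\cU$ on $\nn$. For each countable limit ordinal $\lambda$, fix ordinals $0<\lambda[n]\uparrow\lambda$. The Schreier family $\cS_0$ consists of the sets with at most one element. The members of $\cS_{\alpha+1}$ are the unions of sets $n\le E_1<\ldots<E_n$ from $\cS_\alpha$. For limit $\lambda$, a set $E$ is in $\cS_\lambda$ if $n\le E\in\cS_{\lambda[n]}$ for some $n$. These families are hereditary, spreading, and compact. If $\beta\le\alpha$, every member of $\cS_\beta$ with sufficiently large minimum lies in $\cS_\alpha$. As a tree under end extension, $\cS_\alpha$ has rank $\omega^\alpha$ at its root.

We use the following form of the boundedness theorem \cite[Theorem 31.1]{Kechris}. The trees to which we apply it are defined by countably many norm inequalities, so they are Borel.

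\begin{lemma}\label{bdd}
A Borel tree $\mathcal T$ of finite block sequences which has no infinite branch has countable rank. In particular, $\mathcal T$ has an infinite branch if for every $\alpha<\omega_1$ there is a block sequence $(u_k)$ such that $(u_k)_{k\in F}\in\mathcal T$ for all $F\in\cS_\alpha$.
\end{lemma}

\section{Block stability}

In this section, $X$ is reflexive, has a normalized $1$-unconditional basis, and has $D$-bounded distortion.

\begin{theorem}\label{stable}
$X$ has a $C$-block stable block sequence, where $C$ depends only on $D$.
\end{theorem}

We deduce this from a one-sided estimate and its dual. Say that a basis has \emph{property} $(R_L)$ if
\begin{equation}\label{RL}
\Bigl\|\sum_j y_j\Bigr\|\le L\Bigl\|\sum_j(z_j'+z_j'')\Bigr\|
\end{equation}
whenever $z_1'<z_1''<y_1<z_2'<z_2''<y_2<\ldots$ is a finite sequence with $\|y_j\|\le\min\{\|z_j'\|,\|z_j''\|\}$.

\begin{proposition}\label{onesided}
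There is $L=L(D)$ with the following two properties.
\begin{enumerate}[(i)]
\item For some block subspace $Y$ of $X$, the basis of $Y$ has $(R_L)$.
\item For some block subspace $Y$ of $X$, the dual basis of $Y^*$ has $(R_L)$.
\end{enumerate}
\end{proposition}

The idea is as follows. Bounded distortion prevents a convex function from distinguishing two distant vectors except through their norms, up to a factor $D$. We can therefore replace blocks one at a time, and each block is multiplied by a constant only once. Since only countably many convex functions can be stabilized, we construct a single transfinite pattern against which all sequences of norms are measured.

We prove $(i)$ and $(ii)$ together, and call them the primal and dual cases. Let $Y$ be a block subspace with normalized basis $(u_k)$.
\begin{itemize}
\item In the primal case, $V$ is the space of finitely supported vectors of $X$, $V_Y$ is the linear span of $(u_k)$, and $[v]=\{v\}$ for $v\in V_Y$.
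\item In the dual case, $V$ is the space of finitely supported members of $X^*$, and $V_Y$ is the linear span of $(u_k^*)$ in $Y^*$. For $v\in V_Y$, $[v]$ is the set of extensions of $v$ to $X$ which are supported in $\bigcup_{k\in\supp v}\supp u_k$.
\end{itemize}
In both cases $[v]$ is a finite dimensional affine subset of $V$, $\|v\|=\min_{g\in[v]}\|g\|$, and $[v+w]=[v]+[w]$ when $v<w$. We write $v>n$ if $u_k>n$ for all $k\in\supp v$.

A \emph{potential} is a convex, $1$-Lipschitz function $\varphi$ on $V$ such that $\varphi\ge\|\cdot\|$, and $\varphi(x)\le\varphi(y)$ whenever $|x|\le|y|$ coordinatewise. For $x\in V$, $v\in V_Y$, and $t\ge0$, put $\varphi(x;v)=\min_{g\in[v]}\varphi(x+g)$ and
\begin{align*}
A_t\varphi(x)&=\lim_n\,\sup\{\varphi(x;v):v\in V_Y,\ v>n,\ \|v\|\le t\},\\
B_t\varphi(x)&=\lim_n\,\inf\{\varphi(x;v):v\in V_Y,\ v>n,\ \|v\|\ge t\}.
\end{align*}
Both functions are $1$-Lipschitz and dominate $\varphi$. Since $\varphi(\cdot\,;v)$ is convex, $A_t\varphi$ is a potential.

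When $Y$ is replaced by $Z\le Y$, $A_t\varphi$ can only decrease and $B_t\varphi$ can only increase. In the primal case this is clear. In the dual case, for $A_t$ we extend $v\in V_Z$ to $Y$ without increasing its norm, and for $B_t$ we restrict a minimizing $g\in[v]$ to $Y$.

\begin{lemma}\label{ramsey}
Given countably many potentials, every block subspace contains a block subspace $Y$ for which $A_t\varphi\le B_{Dt}\varphi$ for each of these potentials $\varphi$ and all $t\ge0$.
\end{lemma}

\begin{proof}
Fix $\varphi$, a vector $x$ with rational coordinates, and a rational $c>\varphi(x)$. The set
$$H=\{g\in V:g>x,\ \varphi(x+g)\le c\}$$
is the unit ball of an equivalent $1$-unconditional norm on a tail of $V$. In the primal case, choose $Y$ on which this norm is $D$-stable. In the dual case, do the same for the norm $y\mapsto\sup_{g\in H}g(y)$. Using the Hahn-Banach theorem in the dual case, we obtain $\rho>0$ such that for $v\in V_Y$,
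$$\|v\|\le\rho\ \Longrightarrow\ [v]\cap H\ne\varnothing\ \Longrightarrow\ \|v\|\le D\rho.$$
Thus $A_t\varphi(x)\le c$ if $t\le\rho$, and $B_{Dt}\varphi(x)\ge c$ if $t>\rho$. Diagonalize over all triples $(\varphi,x,c)$. Then no rational $c$ satisfies $B_{Dt}\varphi(x)<c<A_t\varphi(x)$. This proves the inequality at rational $x$, and continuity gives the rest.
\end{proof}

The \emph{patterns} form the smallest class of formal expressions which contains a symbol $\langle t\rangle$ for each $t\ge0$ and is closed under two operations: concatenation $PQ$, and the formation of $\lim_NP_N$ from a sequence of patterns. We call $P$ and $Q$, respectively the $P_N$, the \emph{constituents}. Define
$$A_{\langle t\rangle}=A_t,\qquad A_{PQ}=A_PA_Q,\qquad A_{\lim P_N}\varphi=\lim_{N\to\cU}A_{P_N}\varphi,$$
where the limit is pointwise. Each $A_P\varphi$ is a potential or is identically $\infty$. Put $\varphi_P=A_P\|\cdot\|$, and call $|P|=\varphi_P(0)$ the \emph{size} of $P$. These quantities depend on $Y$ and can only decrease when $Y$ does. We regard $\langle0\rangle$ as the empty pattern.

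The operators $A_P$ preserve order and commute with translations and with the addition of constants. Since $\varphi(x+y)\le\varphi(x)+\|y\|$, it follows that
$$\varphi\le A_P\varphi\le\varphi+|P|,\qquad |P|\le|PQ|\le|P|+|Q|.$$
If $sP$ denotes the pattern obtained by multiplying all numbers in $P$ by $s>0$, then $|sP|=s|P|$.

Put $\kappa=2D^2$. The next lemma says that a pattern, however long, acts like a single vector of comparable norm.

\begin{lemma}\label{sandwich}
Let $\mathcal P$ be a countable set of patterns which contains $\langle0\rangle$ and is closed under concatenation and under taking constituents. Every block subspace contains a block subspace $Y$ such that the functions $\varphi_P$, $P\in\mathcal P$, are the same for all $Z\le Y$. If these functions are finite, we may also arrange that
$$A_{|P|/\kappa}\varphi_Q\le\varphi_{PQ}\le B_{\kappa|P|}\varphi_Q\qquad(P,Q\in\mathcal P).$$
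\end{lemma}

\begin{proof}
A monotone $[0,\infty]$-valued function of $Y$ can be made constant below some block subspace: repeatedly approach its infimum over further subspaces, and diagonalize. Do this for $\varphi_P(x)$ for all $P\in\mathcal P$ and all rational $x$. This proves the first statement. For the second, apply Lemma \ref{ramsey} to the potentials $\varphi_Q$, $Q\in\mathcal P$.

Let $(b_k)$ be the normalized basis of $V_Y$. We associate with each pattern an ultrafilter on $V_Y$, and denote limits along it by $\lim_{v\to P}$. The definition is
$$\lim_{v\to\langle t\rangle}h(v)=\lim_{k\to\cU}h(tb_k),\qquad\lim_{v\to PQ}h(v)=\lim_{v\to P}\lim_{w\to Q}h(v+w),$$
and $\lim_{v\to P}=\lim_{N\to\cU}\lim_{v\to P_N}$ when $P=\lim P_N$. Each of these ultrafilters contains $\{v:v>n\}$ for every $n$. We claim that for $P\in\mathcal P$ and $\varphi\in\{\varphi_Q:Q\in\mathcal P\}$,
\begin{equation}\label{ultra}
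\lim_{v\to P}\varphi(x;v)\le A_P\varphi(x)\le\lim_{v\to P}\varphi(x;Dv).
\end{equation}
We argue by induction on $P$. For $\langle t\rangle$ this follows from Lemma \ref{ramsey}, and the limit step is immediate. For a concatenation $PP'$, we apply the inductive hypothesis to $P'$ and then to $P$, using the identity
$$\lim_{w\to P'}\varphi(x;v+w)=\min_{g\in[v]}\lim_{w\to P'}\varphi(x+g;w)$$
and its analogue for $Dv,Dw$. The identity holds because $[v]$ is finite dimensional, the functions $g\mapsto\varphi(x+g;w)$ are $1$-Lipschitz, and they dominate $\|x+g\|$ for distant $w$.

The lemma is trivial if $|P|=0$. Otherwise, \eqref{ultra} with $\varphi=\|\cdot\|$ and $x=0$ shows that $|P|/2D\le\|v\|\le2|P|$ for almost every $v$ along $P$. Another application of \eqref{ultra}, together with Lemma \ref{ramsey}, gives
$$A_{|P|/\kappa}\varphi\le B_{|P|/2D}\varphi\le A_P\varphi\le A_{2D|P|}\varphi\le B_{\kappa|P|}\varphi.$$
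\end{proof}

Define the powers of a pattern by $R^0=\langle0\rangle$, $R^1=R$, $R^{\beta+1}=RR^\beta$ for $\beta\ge1$, and $R^\lambda=\lim_NR^{\lambda[N]}$ for limit $\lambda$.

\begin{lemma}\label{ruler}
For every $\gamma_0<\omega_1$ there are a block subspace $Y$, patterns $R_\gamma$ $(\gamma\le\gamma_0)$, countable ordinals $\beta_\gamma$, and numbers $\lambda_\gamma\in(2,3]$ $(\gamma<\gamma_0)$ such that
$$R_0=\langle1\rangle,\qquad R_{\gamma+1}=\lambda_\gamma^{-1}R_\gamma^{\beta_\gamma},\qquad R_\gamma=\lim_NR_{\gamma[N]}\ \text{ for limit }\gamma.$$
Moreover, for every $Z\le Y$ we have $|R_\gamma|=1$, and $1\le|R_\gamma^\beta|\le3$ for $1\le\beta\le\beta_\gamma$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the tree of finite block sequences $(g_i)$ in $V$ with $\|g_i\|\ge1/\kappa$ and $\|\sum g_i\|\le3$. By reflexivity it has no infinite branch, so its root has a countable rank $\zeta$.

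We construct the $R_\gamma$ recursively along a decreasing chain of block subspaces, diagonalizing at limit stages. Suppose $R=R_\gamma$ is defined. Apply Lemma \ref{sandwich} to the set generated by the $R^\beta$, $\beta\le\zeta+1$. We claim that one of these powers has size greater than $2$.

If not, the inequalities of Lemma \ref{sandwich} are available. We show by induction on $\beta\le\zeta+1$ that a node of $\mathcal T$ whose sum $x$ satisfies $\varphi_{R^\beta}(x)<3$ has rank at least $\beta$. If $\varphi_{R^{\beta+1}}(x)<3$, then $A_{1/\kappa}\varphi_{R^\beta}(x)<3$. Hence there is $g>x$ with $\|g\|\ge1/\kappa$ and $\varphi_{R^\beta}(x+g)<3$, which gives the successor step. For limit $\beta$, we have $\varphi_{R^{\beta[N]}}(x)<3$ for infinitely many $N$. Thus the root has rank at least $\zeta+1$, a contradiction.

Let $\beta_\gamma$ be the least $\beta$ with $|R^\beta|>2$, and put $\lambda_\gamma=|R^{\beta_\gamma}|$. The ordinal $\beta_\gamma$ cannot be a limit, so $\lambda_\gamma\le1+2$. The bound $|R^\beta|\ge1$ for $\beta\ge1$ follows by induction.
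\end{proof}

\begin{proof}[Proof of Proposition \ref{onesided}]
Fix $\alpha<\omega_1$, and let $\rho(F)$ be the rank of $F$ in the tree $\cS_\alpha$. Apply Lemma \ref{ruler} with $\gamma_0=\omega\cdot\rho(\varnothing)$. Then apply Lemma \ref{sandwich} to the set generated by $R_{\gamma_0}$, obtaining $Y$. By Lemma \ref{bdd}, it suffices to select a subsequence $(u_k)$ of the basis of $Y$ so that \eqref{RL} holds for $(u_k)$, respectively $(u_k^*)$, whenever the indices $k_j=\min\supp z_j'$ form a member of $\cS_\alpha$.

\emph{Words.} A \emph{factor} is one of the patterns $sR_\gamma^\beta$, $\beta\ge1$, which occur in $R_{\gamma_0}$. Here $0<s\le1$, and we call $\gamma$ the \emph{level}. A \emph{word} is a finite list of factors, which we also regard as their concatenation. We \emph{refine} a word by changing its first factor $sR_\gamma^\beta$ as follows.
\begin{enumerate}[(1)]
\item If $\beta$ is a limit, replace the factor by some $sR_\gamma^{\beta[N]}$.
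\item If $\beta=\beta'+1>1$, replace it by the two factors $sR_\gamma$ and $sR_\gamma^{\beta'}$.
\item If $\beta=1$ and $\gamma$ is a limit, replace it by some $sR_{\gamma[N]}$.
\item If $\beta=1$ and $\gamma=\gamma'+1$, rewrite it as $(s/\lambda_{\gamma'})R_{\gamma'}^{\beta_{\gamma'}}$.
\end{enumerate}
Only $sR_0$ cannot be refined, and each step lowers the pair $(\gamma,\beta)$ of the first factor lexicographically. Steps (2) and (4) do not change the potential $\varphi_W$ of the word $W$. In steps (1) and (3), for $\cU$-almost every $N$, the size of the first factor changes as little as we please, and so does $\varphi_W$ on any given compact set.

\emph{Selection of the subsequence.} We choose the $u_k$ together with finite sets $\Sigma_k$ of words, starting with $\Sigma_1=\{R_{\gamma_0}\}$. At stage $k$, let $\Omega_k$ be the compact set of those $x\in V$ with $\|x\|\le2$ which are supported in $[1,\max\supp u_{k-1}]$, where $\Omega_1=\{0\}$. Let
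$$\Gamma_k=\{\omega\cdot\rho(F)+i:F\in\cS_\alpha,\ F\subset[1,k],\ 0\le i\le k+2\}.$$
For each $W\in\Sigma_k$ and $t\in\{2^{-1},\ldots,2^{-k}\}$, we define two moves. Each produces a word $PW'$ and then deletes $P$.
\begin{enumerate}[(a)]
\item Write $W=PW'$, where $P$ is the longest initial word, possibly empty, with $|P|\le t$.
\item If the first factor of $W$ has size greater than $t/2$, refine until this is no longer so. In steps (1) and (3), keep that size greater than $t/2$, and keep the total change of the potential on $\Omega_k$ below $2^{-k-3}$. In step (3), also take $\gamma[N]$ above every member of $\Gamma_k$ which is less than $\gamma$. Unless we are stopped by a factor $sR_0$, we reach a word $PW'$ whose first factor $P$ satisfies $t/6<|P|\le t/2$. If we are stopped, the move is undefined.
\end{enumerate}
Let $\Sigma_{k+1}$ consist of $\Sigma_k$ and all the resulting words $W'$. By Lemma \ref{sandwich} and compactness, we can choose $u_k$ so far out that the following holds for each of these moves, each $x\in\Omega_k$, and each $v\in V_Y$ supported from $u_k$ onward:
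\begin{align}
\|v\|\le|P|/\kappa&\ \Longrightarrow\ \varphi_{W'}(x;v)\le\varphi_W(x)+2^{-k-2},\label{up}\\
\|v\|\ge\kappa|P|&\ \Longrightarrow\ \varphi_{W'}(x;v)\ge\varphi_W(x)-2^{-k-2}.\label{down}
\end{align}

\emph{The estimate.} Let $z_j',z_j'',y_j$ be nonzero vectors as in \eqref{RL}, with $\{k_j\}\in\cS_\alpha$. Normalize so that $\|\sum(z_j'+z_j'')\|=1/2\kappa$. Choose $g_j'\in[\kappa z_j']$ and $g_j''\in[\kappa z_j'']$ with $\|\sum(g_j'+g_j'')\|=1/2$. Let $t_j$ be the power of $2$ with $t_j\le\|y_j\|<2t_j$. Discard those $j$ with $t_j<2^{-k_j}$. The norms of the discarded $y_j$ sum to at most $1$.

We process the remaining indices in order. We maintain a word $W$ and two vectors $x^-,x^+\in V$, starting from $R_{\gamma_0},0,0$. Each stage will be used at most once, so \eqref{up} and \eqref{down} will give
\begin{equation}\label{inv}
\varphi_W(x^-)\ge3/4,\qquad\|x^+\|\le\varphi_W(x^+)\le5/4
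\end{equation}
throughout. The vector $x^-$ will be a sum of some of the $g_j',g_j''$, so $\|x^-\|\le1/2$. In particular, $W$ never becomes empty, and both vectors lie in $\Omega_k$ when stage $k$ is used.

To process $j$, make move (a) of stage $k_j$ with $t=t_j$, and add $g_j'$ to $x^-$. This is allowed by \eqref{down}. There are now two cases.

If the deleted word has size at least $t_j/2$, add to $x^+$ the member of $[y_j/12\kappa]$ supplied by \eqref{up}. This finishes the index $j$.

Otherwise leave $x^+$ unchanged, noting that $\varphi_{W'}\le\varphi_W$. By the maximality of the deleted word, the first remaining factor has size greater than $t_j/2$. Make move (b) of stage $k=\min\supp z_j''$ with $t=t_j$. Add $g_j''$ to $x^-$, using \eqref{down}. Since $\|y_j\|/12<t_j/6$, we can also add a member of $[y_j/12\kappa]$ to $x^+$, using \eqref{up}.

We must check that move (b) is defined. Let $F$ be the set of the $k_i$ already processed, and put $F'=F\cup\{k_j\}$. Assume inductively that all factors have level at least $\omega\cdot\rho(F)$, which is at least $\omega\cdot\rho(F')+\omega$. Step (4) at least halves $s$ and is performed only when $s>2^{-k-1}$, so it occurs at most $k+1$ times. By the choice made in step (3), after $i$ occurrences of step (4) the level of the first factor is still at least $\omega\cdot\rho(F')+(k+2-i)$. Thus level $0$ is never reached, and all new factors have level at least $\omega\cdot\rho(F')$.

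At the end, $x^+\in[\sum y_j/12\kappa]$, where the sum is over the processed indices. By \eqref{inv}, the sum of all the $y_j$ has norm at most $15\kappa+1$. Hence $L=2\kappa(15\kappa+1)$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Apply Proposition \ref{onesided}$(i)$, and then apply $(ii)$ inside the resulting subspace. We obtain $Y$, with normalized basis $(u_k)$, such that both $(u_k)$ and $(u_k^*)$ have $(R_L)$. Since $Y$ does not contain $c_0$, it has a normalized block sequence $(w_n)$ such that the coefficients of $w_n$ are at most $2^{-n-3}$ in absolute value. Let $y_j,z_j$ be nonzero vectors in the span of $(w_n)$ with $\|y_j\|\le\|z_j\|$.

Suppose first that $z_1<y_1<z_2<\ldots$. The coordinates of $z_j$ with respect to $(u_k)$ are at most $\|z_j\|/8$. So $z_j$ is a sum of two successive vectors, each of norm at least $\|z_j\|/3$. Therefore
$$\Bigl\|\sum y_j\Bigr\|\le3L\Bigl\|\sum z_j\Bigr\|.$$

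Suppose next that $y_1<z_1<y_2<\ldots$. Let $f\in S_{Y^*}$ norm $\sum y_j$ and have the same signs, and put $t_j=f(y_j)/\|y_j\|$. The coordinates of $y_j$ are at most $2^{-j}\|y_j\|$. Hence the range of $y_j$ can be cut into two intervals $I$, each satisfying $f(Iy_j)\ge(t_j/2-2^{-j})\|y_j\|$, and so $\|If\|\ge t_j/2-2^{-j}$. Let $g_j$ be supported on $\supp z_j$, have norm $\max\{t_j/2-2^{-j},0\}$, and norm $z_j$. Property $(R_L)$ in $Y^*$ gives $\|\sum g_j\|\le L$. Therefore
$$\frac12\Bigl\|\sum y_j\Bigr\|\le\sum\frac{t_j}2\|z_j\|\le(L+1)\Bigl\|\sum z_j\Bigr\|.$$

Now let $x_j,y_j$ be supported in successive intervals $J_j$ with respect to $(w_{2n})$, with $\|y_j\|\le\|x_j\|$. Let $z_j$ be $\|x_j\|$ times the first odd-indexed $w_n$ after $J_j$. The two estimates give $\|\sum y_j\|\le2(L+1)\|\sum z_j\|\le6L(L+1)\|\sum x_j\|$. Thus $(w_{2n})$ is block stable.
\end{proof}

\section{Lower estimates}

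An unconditional basis satisfies a \emph{lower $q$-estimate} with constant $M$ if
$$\Bigl(\sum_l\|S_lx\|^q\Bigr)^{1/q}\le M\|x\|$$
for all $x$ and all pairwise disjoint sets $S_l$. The sets are not required to be successive.

\begin{theorem}\label{lower}
Suppose that $X$ has $D$-bounded distortion and a normalized $1$-unconditional basis which is $C$-block stable and $K$-asymptotic $\ell_p$, where $p<\infty$. Then for every $p<q<\infty$, some block sequence satisfies a lower $q$-estimate.
\end{theorem}

We need a version of the usual construction of repeated averages.

\begin{lemma}\label{avg}
In the setting of Theorem \ref{lower}, let $(u_k)$ be a normalized block sequence and put $m_k=\max\supp u_k$. Let $\alpha<\omega_1$, $n\in\nn$, and $\ee>0$. Then there is a unit vector $\sum_{k\in F}a_ku_k$ with $n<F\in\cS_{\alpha+1}$ such that $\|\sum_{k\in E}a_ku_k\|\le\ee$ whenever $E\subset F$ and $\{m_k:k\in E\}\in\cS_\alpha$.
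\end{lemma}

\begin{proof}
We use induction on $\alpha$. Choose $N>n$ with $2KN^{-1/p}\le\ee$. For $\alpha=0$, normalize a sum of $N$ of the $u_k$ with $k>N$.

Let $\alpha>0$. For each $r$ there is $\beta<\alpha$ such that, beyond some fixed integer, every member of $\cS_\alpha$ with minimum at most $r$ is a union of at most $r$ members of $\cS_\beta$. Also, distant members of $\cS_{\beta+1}$ lie in $\cS_\alpha$. Choose unit vectors $x_1<\ldots<x_N$ as follows. Let $x_1=u_{N+1}$. Obtain $x_j$, sufficiently far out, from the inductive hypothesis for the $\beta$ associated with $r=\max\supp x_{j-1}$ and with tolerance $1/Nr$. The index set of each $x_j$ is then in $\cS_\alpha$, and their union $F$ is in $\cS_{\alpha+1}$.

For $E$ as in the statement, the first $x_j$ which $E$ meets contributes at most $1$, and each later one contributes at most $1/N$. Since $\|\sum x_j\|\ge N^{1/p}/K$, the normalization of $\sum x_j$ is as required.
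\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Call a normalized block sequence $(\alpha,q,M)$-\emph{good} if the lower $q$-estimate with constant $M$ holds, with respect to this sequence, for all vectors supported on a member of $\cS_\alpha$. Let $Q(\alpha)$ be the statement that for every $q>p$, every block subspace contains an $(\alpha,q,M)$-good sequence for some finite $M$. Let $P(\alpha)$ be the same statement with $M=2D$. By Lemma \ref{bdd}, it suffices to prove $P(\alpha)$ for all $\alpha$. Since $Q(0)$ is trivial, this follows from the next three steps.

\emph{Step 1: $Q(\alpha)$ implies $Q(\alpha+1)$.} With respect to an $(\alpha,q,M)$-good sequence, let $x$ be supported on the union of sets $n\le F_1<\ldots<F_n$ from $\cS_\alpha$. Minkowski's inequality gives
$$\Bigl(\sum_l\|S_lx\|^q\Bigr)^{1/q}\le K\Bigl(\sum_i\Bigl(\sum_l\|S_lF_ix\|^q\Bigr)^{p/q}\Bigr)^{1/p}\le KM\Bigl(\sum_i\|F_ix\|^p\Bigr)^{1/p}\le K^2M\|x\|.$$

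\emph{Step 2: if $\lambda$ is a limit and $P(\alpha)$ holds for all $\alpha<\lambda$, then $Q(\lambda)$ holds.} Choose sequences, each a block sequence of the preceding one, such that the $n$th is $(\lambda[n],q,2D)$-good. Let $(u_k)$ be a diagonal sequence. By block stability, $(u_k)_{k\ge n}$ is $C^2$-equivalent to a subsequence of the $n$th sequence in which $u_k$ corresponds to an index at least $k$. So $(u_k)$ is $(\lambda,q,2DC^2)$-good.

\emph{Step 3: $Q(\alpha+1)$ implies $P(\alpha)$.} Fix $p<r<q$. Take an $(\alpha+1,r,M)$-good sequence as our basis, and put $M'=C^2M$. Define
$$\Phi(x)=\sup\Bigl(\sum_l\|S_lx\|^q\Bigr)^{1/q}.$$
The supremum is over all intervals $I_1<\ldots<I_s$ with $\{\min I_i\}\in\cS_\alpha$ and all disjoint sets $S_l$ which are unions of some of these intervals. Replace each $I_ix$ by a multiple of the basis vector at $\min I_i$ with the same norm. Block stability then shows that $\|\cdot\|\le\Phi\le M'\|\cdot\|$. So $\Phi$ is an equivalent norm, and it is $D$-stable on the span of a normalized block sequence $(u_k)$.

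Define $\eta>0$ by $\eta^{q-r}(M')^r=1$. Let $x=\sum_{k\in F}a_ku_k$ be given by Lemma \ref{avg} with $\ee=\eta/2M'$. Among the decompositions $x=\sum_lx_l$ which come from partitions of $F$, choose one maximizing $\sum\|x_l\|^q$. This maximum is at least $1$, while block stability gives $\sum\|x_l\|^r\le(M')^r$. Hence some part $y=x_l$ has $\|y\|\ge\eta$.

Take $I_i$ and $S_l$ as in the definition of $\Phi$. Write $y=y_0+y_1$, where $y_1$ consists of those terms $a_ku_k$ whose range contains an endpoint of some $I_i$. By spreading, the corresponding numbers $m_k$ form a union of two members of $\cS_\alpha$. Thus $\Phi(y_1)\le2\ee M'\le\|y\|$. The vectors $S_ly_0$ are disjoint sums of whole terms of $y$, so maximality gives $\sum\|S_ly_0\|^q\le\|y\|^q$. Therefore $\Phi(y)\le2\|y\|$.

By stability, $\Phi\le2D\|\cdot\|$ on the span of $(u_k)$. Taking the intervals to be ranges of the $u_k$, we see that $(u_k)$ is $(\alpha,q,2D)$-good.
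\end{proof}

\section{Distortion}

\begin{theorem}\label{distort}
Suppose that $X$ has a block stable basis which satisfies a lower $q$-estimate for some $q<\infty$, and that $X$ does not contain $\ell_1$. Then $X$ is arbitrarily distortable.
\end{theorem}

Arbitrary distortability is an isomorphic invariant. We may therefore make the basis normalized and $1$-unconditional, and then pass to the norm $\sup(\sum_l\|S_lx\|^q)^{1/q}$, for which the lower $q$-estimate has constant $1$. Let $C$ be the block stability constant for this norm. If $x,f\ge0$ and $\|x\|=\|f\|=f(x)=1$, then for every $E\subset\nn$,
\begin{equation}\label{ac}
\|Ex\|^q\le1-\|x-Ex\|^q\le1-(1-f(Ex))^q\le qf(Ex).
\end{equation}

Fix $\ee>0$. Choose $0<\delta<1$ so small that
$$2(C+1)\delta+(4q\delta)^{1/q}\le\ee\qquad\text{and}\qquad(C+1)\delta+C^2(qC\delta)^{1/q}\le\ee.$$
In this section, logarithms are taken to the base $\Lambda=(1+1/\delta)^{10}$.

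Let $G$ be the set of nonnegative members of $B_{X^*}$. For $g\in G$ and $n$ with $g(n)>0$, define a nondecreasing function on $[0,\infty)$ by
$$c_{g,n}(r)=-\log\bigl\|[\min\{r,n\},n]\,g\bigr\|.$$
The \emph{orbit} of $(g,n)$ is the sequence given by $r_0=n$ and $r_{j+1}=c_{g,n}(r_j)$. The distorting norm will be $\ee\|\cdot\|+N$, where
$$N(x)=\sup_{g\in G}\ \sum\bigl\{g(n)|x(n)|:\text{the orbit of }(g,n)\text{ meets }[9,23]\bigr\}.$$
Clearly $N$ is a seminorm and $N\le\|\cdot\|$.

Say that a statement about $(g,n)$ holds \emph{on $x$ up to $\eta$} if, for every $g\in G$, the sum of $g(n)|x(n)|$ over those $n$ for which the statement fails is at most $\eta$. We first show that on a given vector, the functions $c_{g,n}$ hardly depend on $g$.

\begin{lemma}\label{rigid}
Let $x$ be a finitely supported unit vector. There are $\frac1{10}$-Lipschitz functions $c_n^x:[0,\infty)\to[0,\infty)$, vanishing on $[0,\min\supp x]$, such that
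$$\sup_r|c_{g,n}(r)-c_n^x(r)|\le1$$
holds on $x$ up to $\ee$.
\end{lemma}

\begin{proof}
We may assume $x\ge0$. Fix $f\in G$ with $f(x)=1$, and define the probability measure $\mu(E)=f(Ex)$. Let $E_0$ be the set of $n$ such that $\mu\{n\}=0$, or $\mu[1,n]<\delta$, or $\mu[r+1,n]<\delta\mu\{r\}$ for some integer $1\le r<n$. Then
$$\mu(E_0)\le\delta+\sum_r\delta\mu\{r\}=2\delta.$$
For $n\in E_0$, put $c_n^x=0$. For $n\notin E_0$ and integers $1\le r\le n$, put
$$h(r)=\log\frac{\|[r,n]x\|}{\mu[r,n]},\qquad c_n^x(r)=\max_{1\le s\le r}h(s)-h(1).$$
We have $0\le h(1)\le\frac1{10}$ and $h(r+1)-h(r)\le\frac1{10}$, and $h$ is constant up to $\min\supp x$. Extend $c_n^x$ linearly between integers, and make it constant on $[0,1]$ and on $[n,\infty)$. It then has the stated form.

Fix $g\in G$ and put $\nu(E)=g(Ex)$. Let $E_1$, $E_2$, $E_3$ be the unions of those intervals $I\subset[1,\max\supp x]$ which satisfy, respectively,
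$$\nu(I)<\delta\|Ig\|\,\|Ix\|,\qquad\nu(I)<\delta\mu(I),\qquad\mu(I)<\delta\nu(I).$$
The union of a finite family of intervals is covered by two subfamilies, each consisting of disjoint intervals. Using \eqref{pair} for the first estimate, we obtain
$$\nu(E_1)\le2C\delta,\qquad\nu(E_2)\le2\delta,\qquad\mu(E_3)\le2\delta.$$
By \eqref{ac}, $\nu(E_0\cup E_3)\le(4q\delta)^{1/q}$. So the union of the four sets has $\nu$-measure at most $\ee$.

If $n\in\supp\nu$ lies outside these sets and $I=[r,n]$, then
$$\delta\,\frac{\mu(I)}{\|Ix\|}\le\|Ig\|\le\delta^{-2}\,\frac{\mu(I)}{\|Ix\|}.$$
Thus $|c_{g,n}-h|\le\frac2{10}$ at the integers of $[1,n]$. Since $c_{g,n}$ is nondecreasing, the same bound holds for the running maximum of $h$. Subtracting $h(1)$ and interpolating each add at most $\frac1{10}$ to the error.
\end{proof}

Fix such functions for every $x$. The \emph{$x$-orbit} of $n$ is given by $o_0=n$ and $o_{j+1}=c_n^x(o_j)$. Since $o_{j+1}\le o_j/10$, it has a first term $\ell^x(n)$ which is at most $\min\supp x$, and all later terms are $0$. If $(r_j)$ is the orbit of $(g,n)$, the Lipschitz condition gives
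\begin{equation}\label{shadow}
|c_{g,n}(r_i)-c_n^x(r_i)|\le M\ \text{ for all }i<j\quad\Longrightarrow\quad|r_j-o_j|\le\tfrac{10}9M.
\end{equation}

\begin{lemma}\label{reset}
Let $(x_i)$ be a normalized block sequence, let $b_i=\max\supp x_i$, and let $R\ge1$. Suppose that for each $i\ge2$, on $x_i$ up to $\eta$, the $x_i$-orbit of $n$ misses $[R,2b_{i-1}]$. Let $k\ge10$ and $m\ge R+2k$. Then there is a unit vector $z>m$ in the span of $(x_i)$ such that, on $z$ up to $C^2(\eta+\ee)+\ee$, the orbit of $(g,n)$ has exactly one term in $(1,m]$, and this term lies in $[k-1,R+2k]$.
\end{lemma}

\begin{proof}
Since $X$ does not contain $\ell_1$, no subsequence of $(e_n^*)$ has bounded partial sums. So there is a finite set $F$ of indices $i$ with $b_{i-1}\ge m$ such that
$$W=\Bigl\|\sum_{i\in F}e_{b_i}^*\Bigr\|\in[\Lambda^k,2\Lambda^k].$$
Choose a unit vector $a=\sum_{i\in F}a_ie_{b_i}\ge0$ with $\sum a_i=W$. Put $z_0=\sum_{i\in F}a_ix_i$ and $z=z_0/\|z_0\|$. By block stability, $\|z_0\|\ge1/C$.

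Fix $g\in G$. Put $J_i=(b_{i-1},b_i]$ and $w_i=\|J_ig\|$, and write $J_ig=w_ig_i$ with $g_i\in G$. By \eqref{pair}, $\sum_{i\in S}w_ia_i\le C\|\sum_{i\in S}a_ie_{b_i}\|$ for every $S\subset F$. We discard the following coordinates, measuring their mass by $g|z|$.
\begin{itemize}
\item The intervals $J_i$ with $w_i<\delta/W$. Their mass is at most $C\delta$.
\item The intervals $J_i$ with $w_i>1/(\delta W)$. For these, $\sum a_i/W\le\delta\sum w_ia_i\le C\delta$. By \eqref{ac} applied to $a$, their mass is at most $C^2(qC\delta)^{1/q}$.
\item Those $n\in J_i$ for which the hypothesis, or the conclusion of Lemma \ref{rigid}, fails for $x_i$ and $(g_i,n)$. Their mass is at most $C^2(\eta+\ee)$.
\item Those $n$ for which $[1,n]$ has mass less than $\delta$. Their mass is at most $\delta$.
\end{itemize}
The total is at most $C^2(\eta+\ee)+\ee$.

Let $n\in J_i$ be a remaining coordinate of positive mass. Then $|-\log w_i-k|\le1$. For $r>b_{i-1}$ we have $c_{g,n}(r)=-\log w_i+c_{g_i,n}(r)$, and hence
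$$c_{g,n}(r)\ge k-1,\qquad|c_{g,n}(r)-c_n^{x_i}(r)|\le k+2.$$
By \eqref{shadow}, $|r_j-o_j|\le2k$ as long as $r_0,\ldots,r_{j-1}>b_{i-1}$. Since $o_j$ is eventually $0$, there is a first $j\ge1$ with $r_j\le b_{i-1}$. For this $j$ we have $o_j\le b_{i-1}+2k\le2b_{i-1}$, so $o_j<R$ by hypothesis. Thus $k-1\le r_j\le R+2k\le m$.

All earlier terms exceed $b_{i-1}\ge m$. For $r\le m$ we have $\|[r,n]g\|\ge\delta$, because $z>m$ and $[1,n]$ has mass at least $\delta$. So all later terms are at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distort}]
Let $(x_i)$ be any normalized block sequence, and let $\mu_i$ be the measure associated with $x_i$ in the proof of Lemma \ref{rigid}. Pass to a subsequence such that $\pi(s)=\lim_i\mu_i\{\ell^{x_i}\le s\}$ exists for every $s\in\nn$. Choose an integer $R\ge2$ with $\sup_s\pi(s)-\pi(R-1)<\ee^q/q$. After passing to a further subsequence, we have for $i\ge2$
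$$x_i>2b_{i-1},\qquad\mu_i\{R\le\ell^{x_i}\le2b_{i-1}\}\le\ee^q/q.$$
By \eqref{ac}, the hypothesis of Lemma \ref{reset} holds with $\eta=\ee$.

The number $R$ depends on the subspace, so we apply the lemma twice. First use it recursively to obtain a normalized block sequence $(y_i)$ of $(x_i)$, where for $i\ge2$ we take $k_i=2\max\supp y_{i-1}+30$. On $y_i$ up to $3C^2\ee$, the orbit of $(g,n)$ misses $(1,k_i-1)$. In particular,
$$N(y_2)\le3C^2\ee.$$
Lemma \ref{rigid} and \eqref{shadow} show that, on $y_i$ up to $4C^2\ee$, the $y_i$-orbit of $n$ misses $[3,2\max\supp y_{i-1}]$.

Now apply Lemma \ref{reset} to $(y_i)$ with $R=3$, $k=10$, and $m=23$. We obtain a unit vector $z$ on which, up to $6C^4\ee$, the orbit of $(g,n)$ meets $[9,23]$. Taking $g$ to norm $|z|$, we get
$$N(z)\ge1-6C^4\ee.$$
Thus every block subspace contains two unit vectors on which the values of $\ee\|\cdot\|+N$ have ratio at least $(1-6C^4\ee)/(4C^2\ee)$. Every subspace contains an arbitrarily small perturbation of a block subspace, and $\ee$ was arbitrary.
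\end{proof}

\section{Stabilization}

We now turn to the converse, which extends the $c_0$ case of Theorem \ref{james}.

\begin{theorem}\label{converse}
Suppose that $X$ has a normalized $1$-unconditional basis which is $C$-block stable and $K$-asymptotic $c_0$. Then every equivalent norm on $X$ is $20KC$-stable on some subspace.
\end{theorem}

\begin{lemma}\label{flat}
Let $(e_n)$ be a normalized $1$-unconditional basis of a space $X$ which does not contain $c_0$. Let $\mathcal K$ be a compact, hereditary family of finite sets, and let $\ee>0$. Then every infinite $L\subset\nn$ supports a block subspace on which $\|Ex\|\le\ee\|x\|$ for all $E\in\mathcal K$.
\end{lemma}

\begin{proof}
It suffices to find a single finitely supported unit vector with this property. We can then choose successive such vectors with tolerances $\ee2^{-j}$ and take their span.

Suppose there is no such vector. Let $H$ be the set of $g\in B_{X^*}$ such that $\supp g\in\mathcal K$ and $g(n)\in\ee2^{-n-1}\mathbb Z$ for all $n$. This set is countable and weak$^*$ compact. Rounding functionals toward zero shows that $\sup_{g\in H}|g(x)|\ge\ee\|x\|/2$ on $[e_n:n\in L]$. So this subspace embeds into $C(H)$. But every subspace of $C(H)$, for $H$ countable and compact, contains $c_0$ \cite{PS}.
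\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Let $|\cdot|$ be an equivalent norm. By Theorem \ref{james}, we may assume that $X$ does not contain $c_0$. Pass to a block subspace $Y$ which nearly minimizes $\sup_{y\in S_Y}|y|$, and rescale. We may then assume that $|\cdot|\le2\|\cdot\|$, and that every block subspace contains a unit vector $y$ with $|y|>1$.

Put $M=5KC$ and fix $\alpha<\omega_1$. By Lemma \ref{bdd}, it suffices to find a block sequence $(x_i)$ such that
\begin{equation}\label{goal}
|v|\ge1/2\qquad\text{whenever }v=\sum_{i\in F}a_ix_i,\quad F\in\cS_\alpha,\quad\|v\|=M.
\end{equation}
We will build $(x_i)$ so that some restriction of each such $v$ is close to one of the vectors $y$ above.

Put $\ee=1/(16M)$ and $\delta_i=\ee2^{-i}/(2K)$. Let $\mathcal K$ consist of all unions $\bigcup_{i\in F}G_i$, where
$$F\in\cS_\alpha,\qquad G_i\subset[i,\infty),\qquad\Bigl\|\sum_{m\in G_i}e_m\Bigr\|\le2/\delta_i.$$
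For each $i$, the possible sets $G_i$ form a compact family of finite sets, since $X$ does not contain $c_0$. The condition $G_i\subset[i,\infty)$ makes the union a continuous function of $F$ and $(G_i)$. Hence $\mathcal K$ is a compact, hereditary family of finite sets.

Call a finitely supported unit vector $y$ \emph{large} if $|y|>1$ and $\|Ey\|\le\ee$ for all $E\in\mathcal K$. By Lemma \ref{flat}, every infinite set supports a large vector.

\emph{The tree.} Let $\mathcal T$ be the tree of finite sets $s$ such that no proper initial segment of $s$ contains the support of a large vector. It is well-founded. Each terminal node $s$ supports a large vector $y_s$, and we choose a functional $f_s$ with $f_s\le|\cdot|$ and $f_s(y_s)>1$. If $s$ is not terminal, then $s\cup\{m\}\in\mathcal T$ for all $m>s$. For such $s$, define recursively
$$y_s=\lim_{m\to\cU}y_{s\cup\{m\}},\qquad f_s=\lim_{m\to\cU}f_{s\cup\{m\}},$$
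where the limits are coordinatewise. Then $\supp y_s\subset s$, $\|y_s\|\le1$, and $\|f_s\|\le2$. The basis is weakly null, being asymptotic $c_0$, so $\lim_mf_s(m)=0$.

We will choose integers $m_1<m_2<\ldots$. Initially only the node $\varnothing$ has been \emph{created}. Each $m_l$ is used to extend one previously created nonterminal node $s$, and so creates $s\cup\{m_l\}$. Whichever node $s$ is to be extended, we can take $m_l$ arbitrarily large and such that
\begin{itemize}
\item at each of $m_1,\ldots,m_{l-1}$, the coordinates of $y_{s\cup\{m_l\}}$ and $f_{s\cup\{m_l\}}$ differ from those of $y_s$ and $f_s$ by at most $\ee2^{-l}$;
\item $|f_{s'}(m_l)|\le\ee2^{-l}$ for every previously created node $s'$.
\end{itemize}
Put $h(m_l)=y_{s\cup\{m_l\}}(m_l)$. By telescoping along initial segments, every created node $s$ satisfies
\begin{equation}\label{tele}
\sum_{m\in s}|y_s(m)-h(m)|\le\ee,\qquad\sum_{l:\,m_l\notin s}|f_s(m_l)|\le2\ee.
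\end{equation}

\emph{The block sequence.} We make the extensions in stages. At stage $i$, list the finitely many pairs $(s,t)$ such that $s$ is a nonterminal node created before this stage and $t$ is a nonzero multiple of $\delta_i$ in $[-M,M]$. All integers used at this stage are taken larger than $i$ plus the number of pairs.

For each pair in turn, extend $s$ one integer at a time along a single branch. Let $p_{s,t}$ be the sum of $h(m)e_m$ over those newly added $m$ for which $|h(m)|\le\delta_i$. Stop as soon as $\|p_{s,t}\|\ge|t|$ or a terminal node is reached. This happens after finitely many steps, and $\|p_{s,t}\|\le|t|+\delta_i\le2|t|$. At the end of the stage, extend $\varnothing$ by one more integer $m$, and put
$$x_i=\sum_{(s,t)}t^{-1}p_{s,t}+e_m.$$
Since the basis is $K$-asymptotic $c_0$, we have $1\le\|x_i\|\le2K$.

\emph{Proof of \eqref{goal}.} Let $v$ be as in \eqref{goal}, so that $|a_i|\le M$. Round each $a_i$ toward zero to a multiple $t_i$ of $\delta_i$, and put $v'=\sum t_ix_i$. Then $\|v-v'\|\le\ee$ and $\|v'\|\le M$.

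Start at the node $\varnothing$, and run through those $i\in F$ with $t_i\ne0$ in increasing order. If the current node $s$ is not terminal, move to the extension made for $(s,t_i)$ at stage $i$, and let $p_i$ be the corresponding vector $p_{s,t_i}$. Let $s$ now denote the last node reached. By \eqref{tele}, $\|\sum_{m\in s}h(m)e_m\|\le2$, and so $\|\sum p_i\|\le2$.

If $s$ were not terminal, we would have $\|t_ix_i\|\le2K\|p_i\|$ for every $i$ with $t_i\ne0$. Block stability would then give $\|v'\|\le4KC<M-\ee$, which is false. So $s$ is terminal.

Let $G_i$ be the set of those $m\in s$ which were added at stage $i$ and satisfy $|h(m)|>\delta_i$. Then $E=\bigcup G_i\in\mathcal K$. The restriction of $v'$ to $s$ is
$$sv'=\sum p_i=\sum_{m\in s\setminus E}h(m)e_m.$$
Since $y_s$ is large, \eqref{tele} gives $\|sv'-y_s\|\le2\ee$. The other coordinates of $v'$ are at most $M$ in absolute value, so \eqref{tele} also gives $|f_s(v'-sv')|\le2\ee M$. Therefore
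$$|v|\ge f_s(v)\ge f_s(y_s)-4\ee-2\ee M-2\ee\ge1/2.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
$(ii)\Rightarrow(i)$. Let $|\cdot|$ be an equivalent norm on a subspace $Y$. If $Y$ contains $\ell_1$, apply Theorem \ref{james} to both norms. Otherwise, take the sequence given by $(ii)$. Renorm its span to make it $1$-unconditional, which costs a factor of at most $C$, and apply Theorem \ref{converse}.

$(i)\Rightarrow(ii)$. Suppose $X$ has $D$-bounded distortion, and let $Y$ be a subspace which does not contain $\ell_1$. If $Y$ contains $c_0$, it contains a sequence $2$-equivalent to the $c_0$ basis, and we are done.

Otherwise, $Y$ contains an unconditional basic sequence by \cite{TJ}. Its span contains neither $c_0$ nor $\ell_1$, so it is reflexive \cite[Theorem 1.c.12]{LT}. A $1$-unconditional equivalent norm is $2D$-stable on a block subspace. Thus, at the cost of constants depending only on $D$, we are in the setting of Section 3. Theorem \ref{stable} gives a normalized block stable sequence $(u_k)$.

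By Ramsey's theorem, we may pass to a subsequence such that, for each $n$, all $n$-term subsequences of $(u_k)_{k\ge n}$ are $2$-equivalent. By block stability, all normalized block sequences $n\le x_1<\ldots<x_n$ are then uniformly equivalent to one another. Krivine's theorem \cite{Krivine} gives $p\in[1,\infty]$ such that, for every $n$, one of these sequences is $2$-equivalent to the basis of $\ell_p^n$. So $(u_k)$ is asymptotic $\ell_p$, with a constant depending only on $D$.

If $p<\infty$, Theorems \ref{lower} and \ref{distort} produce an arbitrarily distortable subspace of $X$, which is impossible. Hence $p=\infty$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{tri} and \ref{schur}]
We use a standard dichotomy. Suppose no subspace of $Y$ has bounded distortion. Choose $Y\supset Y_1\supset Y_2\supset\ldots$ such that $Y_n$ has an equivalent norm which is $n$-stable on no subspace. Let $Z$ be the closed span of linearly independent vectors $y_n\in Y_n$. Each $Z\cap Y_n$ has finite codimension in $Z$, so $Z$ is arbitrarily distortable. On the other hand, an arbitrarily distortable space has no subspace of bounded distortion. A space with a block stable, asymptotic $c_0$ basis satisfies condition $(ii)$ of Theorem \ref{main}, by perturbation to block subspaces. Corollary \ref{tri} now follows from that theorem.

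A normalized asymptotic $c_0$ sequence spans $\ell_\infty^n$ uniformly. It is also weakly null and has no $\ell_1^1$-spreading model subsequence. So it cannot lie in a space of finite cotype, or in a $\xi$-Schur space with $\xi>0$. Corollary \ref{schur} follows from Corollary \ref{tri} and Theorem \ref{james}.
\end{proof}

\section{Examples}

We begin with the examples of \cite[Section 5]{BC}. The Azimi-Hagler space is $\ell_1$ saturated, so it has bounded distortion although it is not $1$-Schur. The Tsirelson spaces $T_{\xi,\vartheta}$ are reflexive and $\xi$-Schur, so each of their subspaces has an arbitrarily distortable subspace. The same conclusion holds for every asymptotic $\ell_1$ space which does not contain $\ell_1$, and for every asymptotic $\ell_p$ space with $1<p<\infty$. No assumption on type or cotype is needed.

When Theorem \ref{distort} applies directly, there is no need to pass to a subspace. For $\ell_p$, $1<p<\infty$, it recovers the arbitrary distortability proved in \cite{OS}. It also applies to $T_{1,1/2}$, whose basis is block stable and satisfies a lower $q$-estimate for each $q>1$ \cite{CJT,CS}.

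Finally, the second alternative in Theorem \ref{main} is much larger than $c_0$. The basis of $T_{\xi,\vartheta}$ is block stable (see \cite{CJT,OSZ}), and \eqref{pair} is symmetric in $X$ and $X^*$. So the dual basis is block stable and asymptotic $c_0$, and $T_{\xi,\vartheta}^*$ is a reflexive space of bounded distortion.

These examples show that the characterization cannot be replaced by a countable list of spaces. Suppose that a separable space $E$ embeds into $T_{\xi,1/2}^*$ for uncountably many $\xi$. Then, with one constant and for uncountably many $\xi$, it contains normalized sequences whose $\cS_\xi$-indexed subsequences are equivalent to the corresponding $\ell_\infty^n$ bases. By the boundedness theorem, $E$ contains $c_0$, which contradicts reflexivity. Hence there is no countable family of Banach spaces such that every space of bounded distortion contains one of them.

\end{document}
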